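# Glauber dynamics for the critical Ising model in three dimensions: crossing probabilities and polynomial mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics for the Ising model on $\mathbb Z^3$ at the critical temperature. We prove that its mixing time is polynomial, for every domain and every boundary condition, assuming one lower bound on ratios of the critical two-point function. The assumption holds if this function is of order $|x|^{-1-\eta}$ with $\eta<1/2$; the predicted value is $\eta\approx0.036$. The proof has two parts. The first is an unconditional inequality, valid on every graph, which bounds the influence between two sets of spins in an arbitrary field by a connection probability of the free, zero-field random-cluster model. The second shows, under the assumption, that critical clusters in three dimensions are unlikely to cross wide annuli.

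## 1. Introduction

### 1.1. Ising model and Glauber dynamics

Let $V$ be a finite graph with couplings $J_{xy}\ge0$, and let $\gamma\in\mathbb R^V$. The *Ising measure* with field $\gamma$ is
$$\mu_{V,\gamma}(\sigma)\propto\exp\Big(\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+\sum_x\gamma_x\sigma_x\Big),\qquad \sigma\in\{-1,1\}^V .$$
On subsets of $\mathbb Z^d$ and on tori, $J_{xy}=\beta$ for nearest neighbors. Fixing some of the spins, or imposing a boundary condition, only changes the field on the others.

A step of the *Glauber dynamics* resamples the spin at a uniformly chosen vertex, given all other spins. Let $\mathsf P(V)$ be the least constant such that
$$\operatorname{Var}f\le \mathsf P(V)\sum_{x\in V}\mathbf E\operatorname{Var}(f\mid\sigma_{V\setminus x})$$
under $\mu_{V,\gamma}$, for all functions $f$ and *all* fields $\gamma$. The total variation mixing time satisfies (Levin and Peres 2017)
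$$t_{\rm mix}\le\big\lceil |V|\,\mathsf P(V)\log(4/\min\mu_{V,\gamma})\big\rceil. \tag{1.1}$$

We write $\phi_V$ for the free *random-cluster measure* on $V$, with cluster weight $2$ and edge parameters $1-e^{-2J_{xy}}$. It does not involve the field. Distances are in the maximum norm, $B_r(x)$ is the ball of radius $r$, $B_r=B_r(0)$, and $\partial B_r=\{x:\|x\|=r\}$.

### 1.2. Mixing at the critical point

Levin, Luczak and Peres (2010) showed that the critical dynamics on the complete graph mixes in order $n^{3/2}$ steps. They conjectured that on the $d$-dimensional torus, too, the mixing time at the critical point $\beta_c$ is polynomial.

Lubetzky and Sly (2012) proved this for $d=2$, using planar crossing estimates. Bauerschmidt and Dagallier (2024) obtained polynomial bounds for $d\ge5$. Their estimate is exponential in the integral of the susceptibility over $\beta$, so it needs the mean-field rate of divergence, which is predicted to fail for $d=3$. We know of no polynomial bound in three dimensions, even one that assumes exact knowledge of the two-point function.

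The equilibrium estimates behind the planar proof are also missing for $d=3$. Polynomial decay of the one-arm probability was announced only recently (arXiv:2612.12311). Scale-invariant upper bounds on crossing probabilities are stronger. For percolation they are the hypothesis from which Borgs, Chayes, Kesten and Spencer (1999) derive hyperscaling.

### 1.3. Results

Let $G(x,y)=\langle\sigma_x\sigma_y\rangle$ on $\mathbb Z^3$ at $\beta_c$, and let $g(r)=G(0,\lceil r\rceil e_1)$. Our assumption is:

**(R)** There are $a<3/2$ and $c>0$ such that $g(s)\ge c\,(r/s)^a g(r)$ whenever $1\le r\le s$.

For the tori $\mathbb T_L=(\mathbb Z/L\mathbb Z)^3$ we also assume:

**(T)** At $\beta_c$, $\langle\sigma_0\sigma_x\rangle_{\mathbb T_L}\le Cg(\|x\|)$, uniformly in $L$ and $x$.

**Theorem 1.** *Assume* (R). *There is a constant $C$ such that $\mathsf P(V)\le L^C$ for all $\beta\le\beta_c$, all $L\ge2$ and all $V\subset B_L\subset\mathbb Z^3$. In particular the mixing time is bounded by a power of $L$, uniformly in the boundary condition. If* (T) *also holds, the same is true for $V=\mathbb T_L$.*

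**Remark 1.** We do not prove (R) or (T), so the conjecture in its unconditional form remains open. Theorem 1 reduces it to a question about the equilibrium two-point function. Condition (R) holds if $g(r)\asymp r^{-1-\eta}$ with $\eta<1/2$. Duminil-Copin and Panis (2025) proved that $\eta\le1/2$ if this exponent exists, so among power laws only the endpoint is left out. The conformal bootstrap gives $\eta\approx0.0363$ (Kos et al. 2016).

The link between dynamics and geometry needs no assumption.

**Theorem 2.** *Let $V$ be any finite graph with $J\ge0$, and let $A,A'\subset V$ be disjoint.*

(i) *For every field $\gamma$ and every increasing function $F$ of $\sigma_{A'}$ with values in $[0,1]$,*
$$\operatorname{Var}_{\mu_{V,\gamma}}\big(\mathbf E[F\mid\sigma_A]\big)\le\tfrac54\,\phi_V(A\leftrightarrow A').$$

(ii) *If $\phi_V(A\leftrightarrow A')\le1/10$, then $\mathsf P(V)\le64\big(\mathsf P(V\setminus A)+\mathsf P(V\setminus A')\big)$.*

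Nothing is wired in Theorem 2. This distinguishes it from the usual comparison of plus and minus boundary conditions, which leads to wired crossing probabilities. The free crossing probabilities are controlled by the next result.

**Theorem 3.** *Assume* (R) *and let $\beta=\beta_c$. There is a constant $C$, and for every $\varepsilon>0$ an integer $K$, such that*
$$\phi_V(0\leftrightarrow\partial B_r)\le C\sqrt{g(r)}\qquad\text{and}\qquad\phi_V(B_r\leftrightarrow\partial B_{Kr})\le\varepsilon$$
*for all finite $V\subset\mathbb Z^3$ and all integers $r\ge1$. Under* (T), *the same holds for $V=\mathbb T_L$ and radii at most $L/4$.*

**Remark 2.** Part (i) of Theorem 2 is built on the inequality of Ding, Song and Sun (2023). The proof of Theorem 3 follows the magnetization while a cluster is explored. This idea comes from the exploration martingales of the metric graph Gaussian free field (Ding and Wirth 2020), where the analogous one-arm bound is due to Cai and Ding (2024) and Drewitz, Prévost and Rodriguez (2025). Here Lemma 2.2 takes the place of Gaussian identities.

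Section 2 collects correlation estimates. Sections 3, 4 and 5 prove Theorems 2, 3 and 1, in that order. Section 6 lists conjectures.

## 2. Preliminaries

For a kernel $\Sigma$ we write $\Sigma(x,A)=\sum_{y\in A}\Sigma(x,y)$. The letters $c,C$ denote positive constants that may change from line to line and may depend on the constants in (R) and (T).

### 2.1. Correlation inequalities

We use the FKG, Griffiths and GHS inequalities, the Edwards–Sokal coupling, and the monotonicity of $\phi_V$ in the couplings; see Grimmett (2006). A field $h\ge0$ is represented by couplings to a ghost vertex $\mathfrak g$ with spin $+1$. In such a field, third cumulants of spins are non-positive, and the covariance of two spins lies between $0$ and their zero-field two-point function.

Ding, Song and Sun (2023) proved that for all $\gamma\in\mathbb R^V$, all $h\ge0$ and all $x\in V$,
$$\langle\sigma_x\rangle_{\gamma+h}-\langle\sigma_x\rangle_{\gamma-h}\le2\langle\sigma_x\rangle_h. \tag{2.1}$$

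We also use random currents (Aizenman 1982). Let $Z=Z_V$ be the total weight of sourceless currents. For a source set $S$, let $[S;F]$ be $Z^{-2}$ times the weighted sum of $F(\mathbf n_1+\mathbf n_2)$ over currents with $\partial\mathbf n_1=S$ and $\partial\mathbf n_2=\emptyset$. Sources are written as words and counted modulo 2. The switching lemma gives
$$\langle\sigma_S\sigma_x\sigma_y\rangle\langle\sigma_x\sigma_y\rangle=[S;\,x\leftrightarrow y]. \tag{2.2}$$

### 2.2. The critical two-point function

In this subsection we assume (R). By Messager and Miracle-Solé (1977), $g$ is non-increasing and $g(3\|x\|)\le G(0,x)\le g(\|x\|)$. Since $2a<3$, for $r\ge1$ we have
$$\sum_{k\le r^3}g(k^{1/3})^j\le Cr^3g(r)^j\quad(j=1,2),\qquad G(x,A)\le Cr^3g(r)\ \text{ if }|A|\le r^3. \tag{2.3}$$
The sliding-scale infrared bound of Aizenman and Duminil-Copin (2021) states that $s^{-2}G(0,B_s)\le Cr^{-2}G(0,B_r)$ for $1\le r\le s$. With (2.3) it yields
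$$g(s)\le C\,(r/s)\,g(r). \tag{2.4}$$

**Lemma 2.1.** *There are an integer $D\ge2$ and a constant $c_1>0$ with the following property. Let $b$ be a cube with $\ell^3$ vertices, and let $b^+$ be the set of vertices within distance $(D-1)\ell$ of $b$. Then the zero-field model on $b^+$ satisfies $\langle\sigma_z\sigma_y\rangle_{b^+}\ge c_1g(\ell)$ for all $z,y\in b$.*

*Proof.* On a large torus $\mathbb T$ of even side, expand $\langle\sigma_z\sigma_y\rangle_{\mathbb T}$ in currents with sources $z,y$. Let $\mathcal C$ be the cluster of $y$. For $\mathcal C\subset b^+$, Griffiths' inequality gives $Z_{\mathbb T\setminus\mathcal C}/Z_{\mathbb T}\le Z_{b^+\setminus\mathcal C}/Z_{b^+}$. So these currents contribute at most $\langle\sigma_z\sigma_y\rangle_{b^+}$.

Otherwise $y$ is joined through $b^+$ to one of the six lattice planes adjacent to $b^+$. Let $\bar y$ be the reflection of $y$ in that plane. We use the switching lemma for reflected currents (Aizenman, Duminil-Copin, Tassion and Warzel 2019). It states that the currents in which $y$ is joined to the fixed set of the reflection, after one half is folded onto the other, contribute exactly $\langle\sigma_z\sigma_{\bar y}\rangle_{\mathbb T}$.

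The critical Gibbs state is unique (Aizenman, Duminil-Copin and Sidoravicius 2015). Letting the torus grow therefore gives
$$\langle\sigma_z\sigma_y\rangle_{b^+}\ge g(3\ell)-6g\big((D-1)\ell\big).$$
By (R) and (2.4), this is at least $c_1g(\ell)$ when $D$ is large. ∎

### 2.3. Transfer of covariances

The next lemma says that a spin which influences a set $A$ must also influence any set $Y$ that is well coupled to $A$.

**Lemma 2.2.** *Consider a finite graph with $J\ge0$ and a non-negative field. Let $\Sigma$ be the covariance of the spins and $\Gamma$ the zero-field two-point function. Suppose that every $z\in A$ satisfies*
$$\Sigma(z,Y)\ge u>0,\qquad\Gamma(z,Y)\le U,\qquad\Gamma(z,A)\le\chi.$$
*Then $\Sigma(w,A)\le2U\chi u^{-2}\,\Sigma(w,Y)$ for every vertex $w$.*

*Proof.* Let $m_x=\langle\sigma_x\rangle$. Define a measure by $\mathsf w_y(F)=[wy;\,F\mathbf 1_{w\not\leftrightarrow\mathfrak g}]$. By (2.2) its total mass is $\Sigma(w,y)$. Let $\mathcal C$ be the cluster of $w$. We first show that
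$$\mathsf w_y(z\in\mathcal C)\ge\Sigma(w,z)\,\Sigma(z,y). \tag{2.5}$$
Let $m_z'$ be the magnetization at $z$ after $\mathcal C$ is deleted, with $m_z'=0$ for $z\in\mathcal C$. By (2.2) and conditioning on $\mathcal C$,
$$\langle\sigma_w\sigma_y\sigma_z\rangle m_z-\langle\sigma_w\sigma_z\rangle\langle\sigma_z\sigma_y\rangle=[wy;\,\mathbf 1_{z\leftrightarrow\mathfrak g}-\mathbf 1_{z\leftrightarrow y}]=\mathsf w_y(m_z'^2)-\mathsf w_y(z\in\mathcal C).$$
In the same way,
$$\begin{aligned}\langle\sigma_w\sigma_y\sigma_z\rangle-\langle\sigma_w\sigma_z\rangle m_y&-\langle\sigma_y\sigma_z\rangle m_w+\langle\sigma_w\sigma_y\rangle m_z\\&=[wyz\mathfrak g;\,1-\mathbf 1_{y\leftrightarrow\mathfrak g}-\mathbf 1_{w\leftrightarrow\mathfrak g}+\mathbf 1_{z\leftrightarrow\mathfrak g}]=2\,\mathsf w_y(m_z').\end{aligned}$$
Here the integrand is $2$ when $z$ is the only one of the three points joined to $\mathfrak g$, and $0$ otherwise. Inserting $m_z'^2\ge2m_zm_z'-m_z^2$ in the first identity and using the second gives (2.5).

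Now consider a zero-field graph with two-point function $\Gamma'$. There $[wy;z'\in\mathcal C]=\Gamma'(w,z')\Gamma'(z',y)$. Subtracting (2.5), applied to $z'$ with $z$ as the ghost, gives
$$[wy;\,z,z'\in\mathcal C]\le\Gamma'(w,z)\Gamma'(z,z')\Gamma'(z',y)+\Gamma'(w,z')\Gamma'(z',z)\Gamma'(z,y). \tag{2.6}$$
Inequality (2.6), and in essence (2.5), are due to Aizenman and Duminil-Copin (2021, Appendix A).

Condition on the cluster of $\mathfrak g$. This writes $\mathsf w_y$ as an average of the measures $[wy;\,\cdot\,]$ over random zero-field subgraphs, whose law does not depend on $y$. Their two-point functions satisfy $\Gamma'\le\Gamma$ and have mean $\Sigma$. Put $\mathsf w=\sum_{y\in Y}\mathsf w_y$ and $N=|\mathcal C\cap A|$. Then
$$\mathsf w(1)=\Sigma(w,Y),\qquad\mathsf w(N)\ge u\,\Sigma(w,A),\qquad\mathsf w(N^2)\le2U\chi\,\Sigma(w,A).$$
The Cauchy–Schwarz inequality completes the proof. ∎

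## 3. Influence in an arbitrary field

In this section we prove Theorem 2.

### 3.1. Variance bound

*Proof of Theorem 2(i).* Write $\mathcal V(\gamma)$ for the variance to be bounded. We prove a stronger statement about two fields $\gamma^+\ge\gamma^-$. Put
$$h=\tfrac12(\gamma^+-\gamma^-),\qquad \Delta=\mu_{V,\gamma^+}(F)-\mu_{V,\gamma^-}(F).$$
Let $\Theta$ be the probability that $A'$ is connected to $A\cup\{\mathfrak g\}$ in the random-cluster model with ghost couplings $h$. The claim is that, for either sign,
$$\mathcal V(\gamma^\pm)+\Delta^2\le\tfrac54\,\Theta. \tag{3.1}$$
We use induction on $|V|$, and then on the size of the support of $h$.

*Case $h=0$.* If $A$ is empty, the left side vanishes. Otherwise pick $x\in A$. Conditioning on $\sigma_x=\pm1$ gives the fields $\gamma\pm J_{x\cdot}$ on $V\setminus x$. For this pair, $x$ plays the role of the ghost and $\Theta$ is unchanged. By the total variance formula, $\mathcal V(\gamma)$ is at most the larger of the two left sides of (3.1) for this pair. The induction hypothesis applies.

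*Case $h_w>0$ for some $w$.* Let $\alpha^\pm=\mu_{V,\gamma^\pm}(\sigma_w=\pm1)$, and let $s^\pm\ge0$ satisfy $s^++s^-=2h_w$. Then
$$\mu_{V,\gamma^\pm}=r^\pm\mu_1^\pm+(1-r^\pm)\mu_0^\pm,\qquad r^\pm=\alpha^\pm(1-e^{-2s^\pm}).$$
Here $\mu_1^\pm$ is the measure conditioned on $\sigma_w=\pm1$, and $\mu_0^\pm$ has field $\gamma_w^\pm\mp s^\pm$ at $w$. By continuity we can choose $s^\pm$ so that $r^+=r^-=:r$.

In the random-cluster model, the edge $w\mathfrak g$ is open with probability $r_*=\alpha_*(1-e^{-2h_w})$, where $\alpha_*=\mu_{V,h}(\sigma_w=1)$. By (2.1), $\alpha^++\alpha^-\le2\alpha_*$. Since $1-e^{-2s}$ is log-concave in $s$,
$$r^2=\alpha^+\alpha^-(1-e^{-2s^+})(1-e^{-2s^-})\le r_*^2.$$
The pair $\mu_0^\pm$ corresponds to deleting the edge $w\mathfrak g$, and the pair $\mu_1^\pm$ to contracting it. Denote their quantities by the subscripts $0$ and $1$. Then $\Theta=r_*\Theta_1+(1-r_*)\Theta_0$ with $\Theta_1\ge\Theta_0$. Both pairs satisfy (3.1) by induction, with one exception: the pair $\mu_1^\pm$ when $w\in A'$. There $\Theta_1=1$ and the left side is at most $1/4+1$, so the bound holds anyway.

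By FKG, the numbers $d^\pm=\pm\big(\mu_1^\pm(F)-\mu_0^\pm(F)\big)$ are non-negative. Revealing the mixture component along with $\sigma_A$ can only increase the variance of the conditional mean. Hence
$$\mathcal V(\gamma^\pm)\le r\mathcal V_1^\pm+(1-r)\mathcal V_0^\pm+r(1-r)(d^\pm)^2.$$
On the other hand, $\Delta_1-\Delta_0=d^++d^-$, so
$$\Delta^2=r\Delta_1^2+(1-r)\Delta_0^2-r(1-r)(d^++d^-)^2.$$
Adding the two displays bounds the left side of (3.1) by $\frac54\big(r\Theta_1+(1-r)\Theta_0\big)\le\frac54\Theta$. ∎

### 3.2. Two-block inequality

Part (i) says little about rare events. We make them typical by changing the field, using stochastic localization (Eldan 2013; Chen and Eldan 2022).

*Proof of Theorem 2(ii).* We may assume that $A$ and $A'$ are non-empty. Fix $\gamma$. Let $F$ be the indicator of an increasing event depending on $\sigma_{A'}$, with probability $\pi$.

Observe $Y_t=t\sigma+W_t$, where $W$ is an independent standard Brownian motion in $\mathbb R^V$. Given the observations up to time $t$, the law of $\sigma$ is $\mu_{V,\gamma+Y_t}$. The conditional mean of $F$ is a continuous martingale converging to $F$, so it hits $1/2$ with probability $2\min(\pi,1-\pi)$. At that moment, part (i) shows that the expected conditional variance of $F$ given $\sigma_A$ is at least $\frac14-\frac18$. Extra conditioning reduces expected variance, so
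$$\mathbf E\operatorname{Var}(F\mid\sigma_A)\ge\tfrac14\min(\pi,1-\pi). \tag{3.2}$$

Let $Q$ and $Q'$ be the conditional expectations given $\sigma_A$ and $\sigma_{A'}$. Then $Q'QQ'$ is a reversible, monotone, positive semidefinite Markov kernel on $\{-1,1\}^{A'}$. Its Dirichlet form at $F$ is the left side of (3.2). Let $\varrho^2$ be its second eigenvalue.

If $\varrho>0$, this eigenvalue has an increasing eigenfunction, as in Nacu (2003). Indeed, increasing functions span all functions, so one of them has a non-zero projection on the eigenspace. That projection is the limit of its centered and rescaled iterates, which are increasing. The proof of Cheeger's inequality uses only the level sets of an eigenfunction. Thus (3.2) gives $1-\varrho^2\ge1/32$.

On functions of mean zero, the projections satisfy $\|Q+Q'\|\le1+\varrho\le2-1/64$. Therefore
$$\operatorname{Var}f\le64\big(\mathbf E\operatorname{Var}(f\mid\sigma_A)+\mathbf E\operatorname{Var}(f\mid\sigma_{A'})\big).$$
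The conditional measures are Ising measures on $V\setminus A$ and $V\setminus A'$. Applying their Poincaré inequalities finishes the proof. ∎

## 4. Crossing probabilities in three dimensions

Throughout this section (R) holds, $\beta=\beta_c$ and $p=1-e^{-2\beta_c}$. Put
$$\theta(r)=\sqrt{g(r)},\qquad v(r)=r^3\theta(r).$$
The graph $V$ is a finite subset of $\mathbb Z^3$ or a torus. We consider only balls that are contained in $V$ and isomorphic to balls of $\mathbb Z^3$. For subsets of $\mathbb Z^3$ this loses nothing, since enlarging $V$ increases $\phi_V$. Assumption (T) enters only in Proposition 4.6.

The aim is to show that a cluster which travels distance $\ell$ usually has volume of order at least $v(\ell)$. We do this by induction on scales. Multiplying the scale by $n$ costs a factor $n^{a/2}\log n$ in probability, but gives $n$ times as many layers in which to succeed. Since $a/2<1$, the induction contracts.

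### 4.1. Exploration and local magnetizations

Explore the cluster of the origin one edge at a time, starting from $K_0=\{0\}$. At step $t$, examine a new edge from $K_t$ to a vertex $w=w_t\notin K_t$, choosing $\|w\|$ as small as possible. If the edge is open, add $w$ to the cluster. Let $(\mathcal F_t)$ be the resulting filtration.

Let $T_R$ be the first time that no such edge has $w\in B_R$. Then $K_{T_R}$ is the cluster of the origin inside $B_R$, and the event $\mathcal A_R=\{0\leftrightarrow\partial B_R\}$ is determined at time $T_R$.

Tile $\mathbb Z^3$ by the cubes $\ell x+[0,\ell)^3$. For such a cube $b$, let $\langle\cdot\rangle_t$ be the Ising measure on $b^+$ with the edges found closed deleted and the spins of $K_t\cap b^+$ fixed to $+1$. Let $m_t$ and $\Sigma_t$ be its magnetization and covariance. Let $\Gamma_t$ be the zero-field two-point function of $b^+\setminus K_t$, extended by zero. Then $\Gamma_t$ is non-increasing in $t$, and
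$$0\le\Sigma_t\le\Gamma_t\le G,\qquad\Gamma_t(z,y)\le\langle\sigma_z\sigma_y\rangle_t. \tag{4.1}$$
For $y\in b$ we write $m_t^\ell(y)$ for $m_t(y)$ when the scale matters. If $\rho$ divides $\ell$, then $m_t^\rho\le m_t^\ell$ by Griffiths' inequality.

**Lemma 4.1.** *The measure $\langle\cdot\rangle_t$ changes only at steps with $w\in b^+$. At such a step, for all $f$,*
$$\langle f\rangle_{t+1}=\langle f\rangle_t+\xi_t\operatorname{Cov}_t(f,\sigma_w),\qquad\mathbf E[\xi_t\mid\mathcal F_t]\ge0, \tag{4.2}$$
*where $\xi_t$ does not depend on $f$ and is positive when the edge is open. In particular $m_t(y)$ and $\langle\sigma_z\sigma_y\rangle_t$ are submartingales. Moreover, for $y\in b$,*
$$m_{t+1}(y)\le(2/p)\,m_t(y)+g(\ell). \tag{4.3}$$

*Proof.* If the edge is open, the measure is conditioned on $\sigma_w=1$. This is (4.2) with $\xi_t=1/(1+m_t(w))$.

Suppose the edge enters $b^+$ from outside. Then closing it changes nothing. Also $\Sigma_t(w,y)\le g(\ell)$, which gives (4.3).

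Suppose the edge lies inside $b^+$. Then $\langle\cdot\rangle_t$ is a mixture of the two possible next measures, and the open one has weight $p(1+m_t(w))/2\ge p/2$. This gives (4.3) and the form of (4.2), with $\xi_t$ of mean zero under these weights. The true opening probability is given by the same formula, with the magnetization computed in all of $V$. That probability is at least as large, so $\mathbf E[\xi_t\mid\mathcal F_t]\ge0$.

The submartingale statements follow from Griffiths' inequality. ∎

The following notation is used whenever a shell $B_{R'}\setminus B_R$ is fixed. We write $\mathbf P,\mathbf E$ for probability and expectation given $\mathcal F_{T_R}$, and time runs from $T_R$ to $T=T_{R'}$. Let $\mathcal B$ be the set of cubes of side $\ell$ with $b^+$ inside the shell. For these cubes, the initial measure is the zero-field measure on $b^+$, and finally $m_T=\mathbf 1_{K_T}$.

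Put $C_0=1+2/p$. For a level $u\ge g(\ell)$, let $\eta_y^u$ be the first time that $m_t(y)\ge u$, and define
$$X_t^{b,u}=\frac1{u\ell^3}\sum_{y\in b}m_{t\wedge\eta_y^u}(y),\qquad X_t^u=\sum_{b\in\mathcal B}X_t^{b,u}.$$
By (4.3), each stopped magnetization is at most $C_0u$. Thus $X^{b,u}$ is a submartingale with values in $[0,C_0]$, started at $0$. A single step affects a bounded number of cubes.

**Lemma 4.2.** *Let $\Psi^b$, $b\in\mathcal B$, be submartingales with values in $[0,C_0]$, where $\Psi^b$ changes only at steps with $w\in b^+$. For every stopping time $\tau\le T$,*
$$\mathbf E\Big[1\wedge\sum_b\Psi_\tau^b\Big]\le C\,\mathbf E\Big[1\wedge\sum_b\Psi_T^b\Big].$$

*Proof.* Split $\mathcal B$ into a bounded number of classes, in each of which the sets $b^+$ are disjoint. Within a class, only one factor of $\prod_b(1-\Psi_t^b/C_0)$ can change at a step, and it is known in advance which one. So the product is a supermartingale. One minus the product is comparable to the minimum of $1$ and the sum over the class. ∎

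### 4.2. Scores of shells

Define the *score* of a shell at scale $\ell$ by
$$N_\ell(R,R')=\ell^{-3}\sum_{b\in\mathcal B}\#\{y\in b:\ \eta_y^{\theta(\ell)}\le T_{R'}\}.$$
It is determined at time $T_{R'}$, and $N_\ell(R,R'')\ge N_\ell(R,R')+N_\ell(R',R'')$.

We say that an integer width $\Lambda$ is *$M$-admissible at scale $\ell$* if, for all $V$ and $R$,
$$\mathbf P(\mathcal A_{R+\Lambda})\le M\,\mathbf E\big[1\wedge N_\ell(R,R+\Lambda)\big].$$
Every larger width is then $M$-admissible as well.

**Lemma 4.3.** *The width $2D\ell$ is $\ell^3$-admissible. If $\Lambda$ is $M$-admissible, then $\lceil2M\rceil\Lambda$ is $2$-admissible.*

*Proof.* A cluster crossing a shell of width $2D\ell$ contains a vertex $y$ of the middle sphere. This vertex has $m_T(y)=1$ and is counted in the score. This proves the first claim.

For the second, consider $k=\lceil2M\rceil$ consecutive shells of width $\Lambda$. Let $s_j$ be the minimum of $1$ and the score of the $j$th shell, and let $S_j=s_1+\dots+s_j$. For each $j\le k$,
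$$\mathbf P(\mathcal A_{R+k\Lambda},\,S_k<1)\le\mathbf P(\mathcal A_{R+j\Lambda},\,S_{j-1}<1)\le M\,\mathbf E[s_j;\,S_{j-1}<1].$$
Since $\sum_js_j\mathbf 1_{S_{j-1}<1}\le2(1\wedge S_k)$, averaging over $j$ bounds the left side by $\mathbf E[1\wedge S_k]$. The same bound holds for $\mathbf P(S_k\ge1)$. ∎

### 4.3. Changing the scale

The following is the main estimate.

**Lemma 4.4.** *There are constants $C$ and $n_0$ with the following property. For every integer $n\ge n_0$, every integer $\rho\ge\rho_0(n)$, and $\ell=n\rho$,*
$$\mathbf E\big[1\wedge N_\rho(R+D\ell,R'-D\ell)\big]\le C\,n^{a/2}\log n\;\mathbf E\big[1\wedge N_\ell(R,R')\big].$$

*Proof.* All local measures in this proof are taken at scale $\ell$, and the constants do not depend on $n$. Set
$$k=\lceil3\log_2n\rceil,\qquad\varepsilon=\frac{c_1}{6C_0^2k},\qquad\lambda=\theta(\rho),\qquad\nu=\frac{\varepsilon g(\ell)}{\lambda}.$$
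We take $n$ so large that $\varepsilon\le1/4$, and $\rho$ so large that $\lambda\le\varepsilon$. Then $g(\ell)\le\nu\le\theta(\ell)\le\lambda$.

Let $\tau$ be the first time that $X^\nu\ge1/4$, or $T$ if there is none. Then $X_\tau^\nu\le C$. Fix $b\in\mathcal B$ and abbreviate $X=X^{b,\nu}$. Steps 1–3 prove that
$$\mathbf E\,\#\{z\in b:\ \eta_z^\lambda\le\tau\}\le C\rho^3\,\mathbf EX_\tau. \tag{4.4}$$

*Step 1: the exploration screens few vertices.* Fix $z,y\in b$, and let
$$S=\eta_z^\lambda\wedge\eta_y^\nu\wedge\tau,\qquad\delta=C_0^2\lambda\nu.$$
Write $\Gamma_t$ for $\Gamma_t(z,y)$. By (4.1), the submartingale $\langle\sigma_z\sigma_y\rangle_t$ lies between $\Gamma_t$ and $\Gamma_t+m_t(z)m_t(y)$. Hence, for every stopping time $s\le S$,
$$\mathbf E[\Gamma_s-\Gamma_S\mid\mathcal F_s]\le C_0\lambda\,\mathbf E[m_S(y)\mid\mathcal F_s]\le\delta. \tag{4.5}$$
The process $\Gamma_t$ drops only when an edge is found open, and then $\langle\sigma_z\sigma_y\rangle_t$ does not decrease. So its jumps up to time $S$ are at most $\delta$.

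We now argue as in the John–Nirenberg inequality (Garsia 1973). By (4.5), the total drop up to time $S$ reaches $3\delta$ with probability at most $\mathbf Em_S(y)/(3\nu)$. Having reached $3j\delta$, it reaches $3(j+1)\delta$ with conditional probability at most $1/2$. Call the pair $(z,y)$ *spoiled* once this drop reaches $3k\delta=c_1g(\ell)/2$. Then
$$\mathbf P\big((z,y)\text{ is ever spoiled}\big)\le n^{-3}\,\mathbf Em_{\tau\wedge\eta_y^\nu}(y)/\nu.$$
Call $z$ *screened* once $\ell^3/4$ of the pairs $(z,y)$ are spoiled. By Markov's inequality,
$$\mathbf E\,\#\{z\in b\text{ ever screened}\}\le4\rho^3\,\mathbf EX_\tau. \tag{4.6}$$

*Step 2: covariances at unscreened vertices.* Call $z\in b$ *live* at time $t$ if $t<\eta_z^\lambda\wedge\tau$ and $z$ is not yet screened. Call it *active* if, in addition, $m_t(z)\ge\lambda/(4C_0)$. Let $Y_t=\{y\in b:\eta_y^\nu>t\}$.

For $t<\tau$ we have $|Y_t|\ge\frac34\ell^3$. So a live $z$ forms unspoiled pairs with at least $\ell^3/2$ vertices $y\in Y_t$. For these, Lemma 2.1 and (4.1) give $\Sigma_t(z,y)\ge c_1g(\ell)/2-\lambda\nu\ge c_1g(\ell)/4$. Together with (2.3),
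$$c\,\ell^3g(\ell)\le\Sigma_t(z,Y_t)\le G(z,Y_t)\le C\ell^3g(\ell). \tag{4.7}$$

We claim that fewer than $\rho^3$ vertices are active at any time. Suppose that $A$ is a set of $\rho^3$ active vertices. Contract $K_t\cap b^+$ to one vertex, and regard the result as a zero-field graph. Its two-point function is $\Sigma_t(z,y)+m_t(z)m_t(y)$. Since $m_t<\lambda$ on $A$ and $m_t<\nu$ on $Y_t$, Lemma 2.2 applies to this graph with $Y=Y_t$, with $u$ and $U$ of order $\ell^3g(\ell)$, and with $\chi=C\rho^3\lambda^2$. Taking the contracted vertex as $w$ gives
$$\frac{\rho^3\lambda}{4C_0}\le\sum_{z\in A}m_t(z)\le\frac{C\rho^3\lambda^2}{\ell^3g(\ell)}\,\nu\ell^3=C\varepsilon\rho^3\lambda.$$
This is impossible for $n\ge n_0$, because $\varepsilon$ is then small. The claim follows.

Now consider a step with $w\in b^+$, and put $\iota_t=\Sigma_t(w,Y_t)/(\nu\ell^3)$. By (4.2), $X_{t+1}-X_t=\xi_t\iota_t$. Apply Lemma 2.2 again, this time to $b^+\setminus K_t$ with its non-negative field. By (4.7) and (2.3), any set $A$ of $j$ live vertices satisfies
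$$\Sigma_t(w,A)\le C\,j\,g(j^{1/3})\,\iota_t/\lambda.$$
So the $j$th largest value of $\Sigma_t(w,z)$ over live $z$ is at most $Cg(j^{1/3})\iota_t/\lambda$. Summing over $j\le\rho^3$ with (2.3), we obtain
$$\sum_{z\text{ active}}\Sigma_t(w,z)\le C\rho^3\lambda\,\iota_t,\qquad\sum_{z\text{ active}}\Sigma_t(w,z)^2\le C\rho^3\lambda^2\iota_t^2. \tag{4.8}$$
The second bound is where $a<3/2$ is needed.

*Step 3: counting the vertices that reach level $\lambda$.* Let $\psi(x)=(x-\lambda/2)_+^2$. It satisfies $\psi(x+d)\le\psi(x)+\psi'(x)d+d^2$, and $0\le\psi'\le\lambda$ on $[0,\lambda]$.

If $z$ is live but not active, then $m_{t+1}(z)\le\lambda/4+g(\ell)\le\lambda/2$ by (4.3), so $\psi(m_t(z))$ stays at zero. By (4.2) and (4.8), therefore,
$$\sum_{z\text{ live}}\mathbf E\big[\psi(m_{t+1}(z))-\psi(m_t(z))\mid\mathcal F_t\big]\le C\rho^3\lambda^2\,\mathbf E\big[(X_{t+1}-X_t)+(X_{t+1}-X_t)^2\mid\mathcal F_t\big].$$
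Sum over $t<\tau$ and take expectations. On the left, the increments for each $z$ telescope to a non-negative number. This number is at least $\lambda^2/4$ if $\eta_z^\lambda\le\tau$ and $z$ is never screened. On the right, since $X$ is a non-negative submartingale,
$$\mathbf E\sum_{t<\tau}(X_{t+1}-X_t)^2\le\mathbf EX_\tau^2\le C_0\,\mathbf EX_\tau.$$
Combined with (4.6), this proves (4.4).

*Step 4: raising the level from $\nu$ to $\theta(\ell)$.* A vertex counted in $N_\rho(R+D\ell,R'-D\ell)$ lies in a cube of $\mathcal B$, and $m^\rho\le m^\ell$. Sum (4.4) over $b$, and use $\mathbf P(\tau<T)\le4\mathbf EX_\tau^\nu$. This gives
$$\mathbf E\big[1\wedge N_\rho(R+D\ell,R'-D\ell)\big]\le C\,\mathbf EX_\tau^\nu.$$
By optional stopping, $\nu\,\mathbf EX_\tau^\nu\le\theta(\ell)\,\mathbf EX_\tau^{\theta(\ell)}$. Comparing term by term, $X_\tau^{\theta(\ell)}\le C_0X_\tau^\nu\le C$. Since $m_T$ takes only the values $0$ and $1$, we also have $X_T^{\theta(\ell)}\le C_0N_\ell(R,R')$. Lemma 4.2 now yields
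$$\mathbf EX_\tau^{\theta(\ell)}\le C\,\mathbf E\big[1\wedge N_\ell(R,R')\big].$$
Finally, $\theta(\ell)/\nu=\theta(\rho)/(\varepsilon\theta(\ell))\le Cn^{a/2}\log n$ by (R). ∎

We can now close the induction. Let $\Lambda(\ell)$ be the least $2$-admissible width at scale $\ell$, which is finite by Lemma 4.3. By Lemma 4.4, the width $\Lambda(\rho)+2Dn\rho$ is $(Cn^{a/2}\log n)$-admissible at scale $n\rho$. Lemma 4.3 then gives
$$\frac{\Lambda(n\rho)}{n\rho}\le Cn^{a/2-1}\log n\cdot\frac{\Lambda(\rho)}{\rho}+Cn^{a/2}\log n.$$
Fix $n$ so that the first coefficient is at most $1/2$. From now on, constants may depend on this $n$. We conclude that there is an integer $C_1$ such that
$$C_1\ell\text{ is $2$-admissible at every scale }\ell=\rho_0n^j,\quad j\ge0. \tag{4.9}$$

### 4.4. Long clusters are large

The next lemma converts score into volume.

**Lemma 4.5.** *For every scale and every shell,*
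$$\mathbf E\big[1\wedge N_\ell(R,R')\big]\le C\,\mathbf E\big[1-e^{-|K_T\setminus B_R|/v(\ell)}\big].$$

*Proof.* Write $v=v(\ell)$. For $b\in\mathcal B$, consider the random-cluster measure associated with $\langle\cdot\rangle_t$. Let $\kappa$ be the number of vertices of $b$ connected to $K_t\cap b^+$ under this measure. Let $H_t^b$ be the mean of $\kappa/v$, and let $\Psi_t^b$ be the mean of $1-e^{-\kappa/v}$. Both are submartingales, by the mixture argument of Lemma 4.1 and FKG. Note that $H_t^b=v^{-1}\sum_{y\in b}m_t(y)$.

Put $M=\sum_{y\in b}\sigma_y$. By the Edwards–Sokal coupling, the third moment of $\kappa$ is at most $\langle M^3\rangle_t$. By GHS, (4.1) and (2.3),
$$\langle M^3\rangle_t\le3\langle M\rangle_t\langle M^2\rangle_t\le3v^3H_t^b\big((H_t^b)^2+C\big).$$
Thus, while $H_t^b$ is bounded, at least half of the mean of $\kappa$ comes from values below $Cv$. In that case $cH_t^b\le\Psi_t^b\le H_t^b$.

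Let $\tau$ be the first time that $H=\sum_bH^b$ is at least $1$, or $T$ if there is none. By (4.3), $H_\tau\le C$. Since $N_\ell\le X_T^{\theta(\ell)}$, optional stopping gives
$$\mathbf E[1\wedge N_\ell]\le\mathbf P(\tau<T)+\mathbf EX_\tau^{\theta(\ell)}\le2\,\mathbf EH_\tau\le C\,\mathbf E\Big[1\wedge\sum_b\Psi_\tau^b\Big].$$
Apply Lemma 4.2, and note that $\Psi_T^b\le|K_T\cap b|/v$. ∎

**Proposition 4.6.** *Let $\mathcal C_0$ be the cluster of the origin, and assume* (T) *if $V$ is a torus. For $1\le s\le R$,*
$$\phi_V(\mathcal A_R)\le C\theta(R), \tag{4.10}$$
$$\phi_V\big(\mathcal A_R,\ |\mathcal C_0\cap B_R|\le v(s)\big)\le C\theta(s)\,e^{-cR/s}. \tag{4.11}$$

*Proof.* Take $\ell$ as in (4.9) and $\Lambda=C_1\ell$. With unconditional expectations, define
$$\kappa_j=|K_{T_{j\Lambda}}|/v(\ell),\qquad e_j=\mathbf Ee^{-\kappa_j},\qquad q_j=\mathbf E[e^{-\kappa_j};\,\mathcal A_{j\Lambda}].$$
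By (4.9) and Lemma 4.5,
$$\phi_V(\mathcal A_\Lambda)\le C\,\mathbf E\kappa_1\qquad\text{and}\qquad q_{j+1}\le C(e_j-e_{j+1}).$$
The two-point function of $V$ is at most $Cg$. Hence $\mathbf E\kappa_1\le C\ell^3g(\ell)/v(\ell)=C\theta(\ell)$.

Off the event $\mathcal A_{j\Lambda}$, the cluster has stopped growing by time $T_{j\Lambda}$. So $e_j-e_{j+i}\le q_j$. Since $q_j$ is non-increasing, summing the second inequality gives $i\,q_{j+i}\le Cq_j$. Therefore $q_j\le C\theta(\ell)e^{-cj}$ for $j\ge1$.

The scales in (4.9) form a geometric progression, and by (R) the functions $\theta$ and $v$ change by bounded factors between consecutive scales. Choosing $\ell$ of order $R$ with $\Lambda\le R$ gives (4.10), which is trivial for bounded $R$. Choosing $\ell$ of order $s$ and $j=\lfloor R/\Lambda\rfloor$ gives (4.11) when $j\ge1$. When $j=0$, it follows from (4.10). ∎

*Proof of Theorem 3.* The one-arm bound is (4.10). For the annulus, let $\delta>0$ be small and $K\ge3$. Suppose first that $\delta r\ge1$. Put
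$$\rho_j=\delta r2^{-j},\qquad r_j=r+\lfloor r2^{-j/2}\rfloor,$$
and let $I$ be the last index with $\rho_I\ge1$. Set $k_j=v(\rho_j)$ for $j\le I$, and $k_{I+1}=1$. For small $\delta$ and $j\le I$,
$$k_{j+1}\ge ck_j,\qquad r_j-r_{j+1}\ge 2^{j/2}\rho_j/(8\delta)\ge\rho_j.$$

Let $\mathcal C$ be a cluster joining $B_r$ to $\partial B_{Kr}$. If $|\mathcal C\cap B_{r_0}|\ge k_0$, then at least $k_0$ vertices of $B_{2r}$ are connected to distance $(K-2)r$. By Markov's inequality, (4.10) and (2.4), this has probability at most
$$Cr^3\theta\big((K-2)r\big)/v(\delta r)\le C\delta^{-3}K^{-1/2}.$$

Otherwise, since $\mathcal C$ meets $B_r$, there is a $j\le I$ with $|\mathcal C\cap B_{r_j}|<k_j$ and $|\mathcal C\cap B_{r_{j+1}}|\ge k_{j+1}$. The event in (4.11), with $R=r_j-r_{j+1}$ and $s=\rho_j$, then occurs around each vertex of $\mathcal C\cap B_{r_{j+1}}$. By Markov's inequality, this case has probability at most
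$$\sum_{j\le I}\frac{Cr^3\theta(\rho_j)}{v(\rho_j)}\,e^{-c2^{j/2}/\delta}\le C\sum_{j\ge0}(2^j/\delta)^3e^{-c2^{j/2}/\delta},$$
which tends to $0$ with $\delta$.

If $\delta r<1$, a union bound over $B_r$ gives the bound $C\delta^{-3}K^{-1/2}$ directly. It remains to choose $\delta$ small and then $K$ large. ∎

## 5. Polynomial mixing

The last step is a recursion on block sizes, as in Lubetzky and Sly (2012).

*Proof of Theorem 1.* Take $K$ from Theorem 3 with $\varepsilon=1/10$. By monotonicity, the crossing bound holds for all subgraphs and all $\beta\le\beta_c$. Let $\mathsf P_\ell$ be the supremum of $\mathsf P(U)$ over $U\subset B_\ell$ and $\beta\le\beta_c$, with $\mathsf P(\emptyset)=0$.

For $\ell\le2K$, every $\mu_{U,\gamma}$ is within a bounded factor of a product measure. So $\mathsf P_\ell\le C$ in this range.

For $\ell>2K$, put $r=\lfloor\ell/(2K)\rfloor$. Given $U\subset B_\ell$ and $x\in\mathbb Z^3$, apply Theorem 2(ii) with $A=U\cap B_r(x)$ and $A'=U\setminus B_{Kr}(x)$. This gives
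$$\mathsf P(U)\le128\max\big\{\mathsf P(U\setminus B_r(x)),\ \mathsf P_{\lfloor\ell/2\rfloor}\big\}.$$
The ball $B_\ell$ is covered by $N\le CK^3$ balls of radius $r$. Removing them one at a time, we find
$$\mathsf P_\ell\le128^N\,\mathsf P_{\lfloor\ell/2\rfloor}.$$
Iterating gives $\mathsf P_L\le L^C$.

On the torus, under (T), the same removal argument with $r=\lfloor L/(4K)\rfloor$ gives $\mathsf P(\mathbb T_L)\le C\,\mathsf P_L$ for $L\ge4K$. Smaller tori are again comparable to product measures.

For any boundary condition, and on the torus, $\log(1/\min\mu)\le C|V|$. The bound on the mixing time follows from (1.1). ∎

**Remark 3.** This section uses neither (R) nor the dimension, except through the crossing bound. In every dimension, and with no further assumption, Theorem 2 gives polynomial mixing in boxes as soon as $\sup_{r,V}\phi_V(B_r\leftrightarrow\partial B_{Kr})\le1/10$ for some $K$.

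## 6. Conjectures

The exponent in Theorem 1 is very large, and we have not tried to reduce it. We expect the following.

(i) Conditions (R) and (T) hold. With Theorem 1, this would settle the conjecture of Levin, Luczak and Peres in three dimensions. Condition (R) is a quantitative form of the divergence of $\sum_xG(0,x)^2$, which Duminil-Copin and Panis (2025) proved.

(ii) The crossing bound of Remark 3 holds for $d=4$, although its analogue for wired boundary conditions should fail there. The proof in Section 4 is borderline in this dimension.

(iii) For $d=3$, the critical mixing time on the torus has the same order as the relaxation time, so that there is no cut-off.
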